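\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Algebraicity and limit of geometric quantizations]{Algebraicity and limit of geometric quantizations along entire imaginary-time flows}
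\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leung and Wang followed holomorphic sections along an imaginary-time Hamiltonian flow, one weight space of a torus symmetry at a time. On a cotangent bundle $T^*M$, the imaginary-time geodesic flow exists for all time when the Grauert tube of $M$ is entire. No symmetry is assumed there, so no weight spaces are given. Burns conjectured that every entire tube is nevertheless an affine algebraic variety.

In this paper we prove Burns's conjecture, for every Stein manifold with a nondegenerate exhaustion that solves the homogeneous Monge--Amp\`ere equation outside a compact set. For an entire tube we deduce that (i) $L^2(M)$ splits canonically into finite-dimensional spaces $\shH_{0,\lambda}$ which obey Weyl's law, and (ii) as the imaginary time goes to infinity, the sections coming from $\shH_{0,\lambda}$ concentrate on the level $|p|=\lambda$ and become parallel along the geodesic flow.
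\end{abstract}
\textbf{MSC 32W20 32Q28 53D50}

\section{Introduction}

The input of geometric quantization is a symplectic manifold $(X,\omega)$, a Hermitian line bundle $(L,\nabla)$ of curvature $-i\omega$, and a polarization $\shP$. The output is the space $\shH_{\shP}$ of sections that are parallel along $\shP$. One way to see how $\shH_\shP$ depends on $\shP$ is to move $\shP$ by a Hamiltonian flow in imaginary time $t$, and to let $t$ go to infinity. Leung and Wang \cite{LW} do this when the Hamiltonian is a strictly convex function of the moment map of a holomorphic torus action. They show that each regular weight space concentrates on the corresponding level of the moment map.

The symmetry plays two roles in their work. It makes the flow exist for all time, and it provides the finite-dimensional weight spaces. We show that, on cotangent bundles and on a larger class of Stein manifolds, existence for all time is by itself enough to produce such spaces.

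Let $M$ be a compact connected real analytic Riemannian manifold, and let $u=|p|$ on $X=T^*M$. The flow of $u^2/2$ in imaginary time turns the vertical polarization into the adapted complex structure, which is defined near the zero section \cite{GS,LS1,HK}. The Grauert tube of $M$ is called \emph{entire} if this structure is defined on all of $X$. An entire tube is an example of the following setting.
\begin{enumerate}
\item[$(*):$] $X$ is a connected Stein manifold of dimension $n$, and $u:X\to\RR$ is a continuous exhaustion. Outside a compact set, $u$ is smooth, $e^u$ is strictly plurisubharmonic, and $(dd^cu)^n=0$.
\end{enumerate}
The substitute for the weight of a holomorphic function $f$ is its degree
$$\deg f=\limsup_{T\to\infty}\frac1T\log\max_{u\le T}|f| .$$
Let $\shA_\lambda$ be the space of holomorphic functions of degree at most $\lambda$, and let $\shA=\bigcup_\lambda\shA_\lambda$. It is not evident that $\shA$ contains any nonconstant function. The problem of whether $(*)$ forces $X$ to be affine algebraic goes back to Burns \cite{Bu}, and for entire tubes it is known as Burns's conjecture \cite{BL}. Our main result answers it.

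\begin{theorem}(Theorem \ref{thm-affine})\label{intro1}
Under the assumption $(*)$, the algebra $\shA$ is finitely generated. Any finite set of generators $F=(f_1,\dots,f_N)$ maps $X$ biholomorphically onto a smooth closed algebraic subvariety of $\CC^N$, and for some $C>0$,
$$C^{-1}u-C\le\log(1+|F|)\le Cu+C\qquad\text{outside a compact set}.$$
\end{theorem}

\begin{corollary}(Corollary \ref{cor-good})
If $M$ has an entire Grauert tube, there is a smooth affine variety over $\RR$ with real locus $M$ and complex locus $T^*M$. In particular $M$ has a good complexification in the sense of Totaro \cite{To}.
\end{corollary}

Next we count these functions. For large $T$, the form $\mu=d^cu\wedge(dd^cu)^{n-1}$ is a volume form on $S=\{u=T\}$, and its mass does not depend on $T$.

\begin{theorem}(Theorem \ref{thm-weyl})
Under the assumption $(*)$, each $\shA_\lambda$ is finite-dimensional, and
$$\dim\shA_\lambda\sim\frac{\mu(S)}{n!}\Big(\frac{\lambda}{2\pi}\Big)^n\qquad(\lambda\to\infty).$$
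\end{theorem}

For an entire tube the right side is $(2\pi)^{-n}\vol\{|p|\le\lambda\}$, the same as in Weyl's law for $\sqrt{\Delta_M}$. Let $\shH_t$ be the quantum space at imaginary time $t$, so that $\shH_0=L^2(M)$. Let $\shH_{0,\lambda}$ be the orthogonal complement in $\shA_\lambda|_M$ of the functions of degree less than $\lambda$. Write $\hat H$ for the pre-quantum operator of $H=u^2/2$, and $R$ for the generator of the unit-speed geodesic flow.

\begin{theorem}(Theorem \ref{thm-limit})\label{intro3}
Let $M$ have an entire Grauert tube. Then $L^2(M)=\widehat\bigoplus_\lambda\shH_{0,\lambda}$, where $\lambda$ runs over a discrete subset of $[0,\infty)$. If $\lambda>0$ and $0\ne s_0\in\shH_{0,\lambda}$, then $s_t=e^{t\hat H}s_0$ lies in $\shH_t$ for all $t>0$, and
$$\lim_{t\to\infty}\frac{\|(u-\lambda)s_t\|+\|\nabla_Rs_t\|}{\|s_t\|}=0 .$$
\end{theorem}

The convergence here is of a different kind from that in \cite{LW}. We do not claim that the polarizations converge, or that suitably normalized $s_t$ converge as distributions.

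The proof of Theorem \ref{intro1} has three steps. First we work with pluricanonical forms in place of functions, because they can be constructed without any curvature assumption. They give $X$ an algebraic structure. Then we use moving Seshadri constants to find regular sections of $K_X^{-1}$ without common zeros. Finally we prove a Phragm\'en--Lindel\"of principle on the leaves of the Monge--Amp\`ere foliation, averaged over invariant sets of the Reeb flow. It shows that these sections have polynomial growth. This is the Ricci curvature bound required by Demailly's criterion for affineness \cite{D2}, and it does not follow directly from $(*)$.

Algebraicity under $(*)$ was known under extra hypotheses: by Stoll \cite{St} and Burns \cite{Bu} when the exhaustion has a single logarithmic pole, and by Burns and Leung \cite{BL} for Zoll metrics on spheres; see also Patrizio and Wong \cite{PW}. Aguilar and Burns announced the case of entire tubes in a preprint \cite{AB}. To our knowledge it has not been published, and the later paper \cite{BL} treats the statement as a conjecture. We use nothing from it.

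Several of our tools are borrowed. The curvature estimate of Lemma \ref{lem-curv} is due in substance to Burns \cite{Bu}; see also \cite{LS1}. The passage from a Siegel-type dimension bound to algebraic charts, and the topological argument for finitely many charts, follow the plan of Demailly \cite{D2}. Pluricanonical forms were used for compactification by Nadel and Tsuji \cite{NT} and by Mok and Zhong \cite{MZ}. With symmetry, quantizations were compared along imaginary-time flows for Lie groups in \cite{Ha,FMMN,BHKMN} and for toric varieties in \cite{BFMN,WY}. The family $\shH_t$ on Grauert tubes was studied by Lempert and Sz\H oke \cite{LS2}. Examples of entire tubes can be found in \cite{Sz}.

\section{Preliminaries}

\subsection{The Monge--Amp\`ere foliation}\label{sec-fol}
We put $d^c=i(\bar\partial-\partial)$ and write psh for plurisubharmonic. Taking a regularized maximum with a strictly psh function changes $u$ only on a compact set. After doing this and adding a constant, we may assume:
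\begin{itemize}
\item $u$ is smooth and psh on $X$, and strictly psh near some point $o$;
\item the conditions in $(*)$ hold on a neighbourhood of $\{u\ge-1\}$.
\end{itemize}
These changes do not affect degrees. In the same way we obtain a smooth strictly psh function $\rho$ on $X$ equal to $u+e^{-u}$ outside a compact set. Thus $\rho-u$ is bounded.

Let $\alpha=d^cu$, and work on $\{u>-1\}$. There $du\neq0$, the form $d\alpha$ is positive on $\xi=\ker du\cap\ker\alpha$, and $\ker d\alpha$ is a complex line transverse to $\xi$. Let $N$ be the section of $\ker d\alpha$ with $du(N)=1$ and $\alpha(N)=0$, and let $R=JN$. Then $du(R)=0$ and $\alpha(R)=1$. By Cartan's formula both flows preserve $du$ and $\alpha$. Hence they preserve $\xi$ and commute.

For $\tau=t+is$, let $x\cdot\tau$ be the image of $x$ under the time $t$ flow of $N$ and the time $s$ flow of $R$. The \emph{leaf} $\tau\mapsto x\cdot\tau$ is a holomorphic map on the half-plane $\Re\tau>-1-u(x)$, and $u(x\cdot\tau)=u(x)+\Re\tau$.

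Put $S=\{u=0\}$ and $\mu=\alpha\wedge(d\alpha)^{n-1}$. The flow of $R$ preserves $\mu$ on $S$, and the flow of $N$ identifies $\{u\ge0\}$ with $S\times[0,\infty)$. In particular $X$ has finite Betti numbers. By Stokes's theorem,
\begin{equation}\label{eq-vol}
\int_X(dd^c\rho)^n=\mu(S).
\end{equation}

Fix a smooth volume form $dV$ on $X$ equal to $du\wedge\mu$ on $\{u>-1\}$. It defines a metric on $K=K_X$ by $|s|^2dV=i^{n^2}s\wedge\bar s$, and so on every $K^j$. Let $\Theta=-dd^c\log|s|^2$, where $s$ is a local holomorphic frame of $K$.

\begin{lemma}\label{lem-curv}
On $\{u>-1\}$ we have $0\le\Theta(N,R)\le(n-1)(1+u)^{-2}$. Consequently:
\begin{enumerate}
\item $\Theta\wedge(dd^cu)^{n-1}$ is integrable on $X$;
\item if $\sigma_1,\dots,\sigma_r$ are holomorphic sections of $K^j$, $j\in\ZZ$, then
$$\log\sum_i|\sigma_i|^2-|j|(n-1)\log(1+u)$$
is subharmonic, or identically $-\infty$, on every leaf.
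\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$, and use the flows to identify $T_{x\cdot\tau}X$ with $T_xX$. Let $e^1,\dots,e^{n-1}$ be a unitary basis of $(1,0)$-forms on $\xi_x$, extended by zero on $N$ and $R$. The complex structure of $\xi_{x\cdot\tau}$ is compatible with $d\alpha$. So its $(1,0)$-forms have a basis
$$\theta^a(\tau)=e^a+\sum_b\beta^a_b(\tau)\,\bar e^b,$$
where $\beta(\tau)$ is a symmetric matrix of operator norm less than one and $\beta(0)=0$.

The vector field $Z=N+iR$ has type $(0,1)$ and equals $2\,\partial/\partial\bar\tau$ on the leaf. Bracketing with $Z$ preserves $\xi\otimes\CC$, and by integrability it preserves $T^{0,1}X$. Hence it preserves $\xi^{0,1}$, which means that $\beta$ is holomorphic in $\tau$. The Schwarz lemma on the half-plane $\Re\tau>-1-u(x)$ gives
$$\|\beta'(0)\|\le\frac1{2(1+u(x))}.$$

Along the leaf write $s=h(\tau)\,(du+i\alpha)\wedge\theta^1\wedge\dots\wedge\theta^{n-1}$. Since $ds=0$ and $\iota_Zs=0$, the Lie derivative of $s$ along $Z$ vanishes, so $h$ is holomorphic. Up to a constant factor, $|s|^2=|h|^2\det(1-\beta\bar\beta)$. Therefore, at $x$,
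$$\Theta(N,R)=-\Delta_\tau\log\det(1-\beta\bar\beta)\big|_{\tau=0}=4\operatorname{tr}\big(\beta'(0)\overline{\beta'(0)}\big),$$
and the estimate follows. Statement (1) holds because $\Theta\wedge(d\alpha)^{n-1}=\Theta(N,R)\,dV$. Statement (2) holds because $-\Delta_\tau\log(1+u)=(1+u)^{-2}$.
\end{proof}

\subsection{A one-parameter family of K\"ahler polarizations}\label{sec-tube}
Let $X=T^*M$ be an entire tube and $u=|p|$. By \cite{GS,LS1}, $u^2$ is strictly psh and $(dd^cu)^n=0$ off $M$, so $(*)$ holds. The map $p\mapsto-p$ is antiholomorphic. We fix the sign of $J$ so that $\theta=d^c(u^2/2)$ is the canonical one-form. Then $N$ is radial and $R$ generates the unit-speed geodesic flow.

Let $\omega=d\theta$, and let $L$ be the trivial bundle with $\nabla=d-i\theta$. As in \cite{LW}, the pre-quantum operator of a function $h$ is $\hat h=-i\nabla_{X_h}+h$, where $\iota_{X_h}\omega=-dh$. We have $X_u=R$ and $\theta(R)=u$. So, for $H=u^2/2$,
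\begin{equation}\label{eq-ops}
\hat u=-iR,\qquad\nabla_R=i(\hat u-u),\qquad\hat H=u\,\hat u-u^2/2 .
\end{equation}

Let $\delta_t(p)=tp$ and $J_t=\delta_t^*J$ for $t>0$. These are the structures given by the imaginary-time flow of $H$ \cite{HK}. We have $\theta=d^c_{J_t}(tu^2/2)$. Hence the $J_t$-holomorphic sections of $L$ are
\begin{equation}\label{eq-st}
s_t=(f\circ\delta_t)\,e^{-tu^2/2},\qquad f\text{ holomorphic on }X .
\end{equation}
The quantum space $\shH_t$ consists of those that are square integrable for $\omega^n/n!$. On a leaf $Nf=-iRf$, so $\partial_ts_t=\hat Hs_t$. At $t=0$ the section $s_0$ is the pull-back of $f|_M$. We therefore write $s_t=e^{t\hat H}s_0$.

\subsection{$L^2$ estimates}
We return to the general setting, with $u$ normalized as in Subsection \ref{sec-fol}.

\begin{definition}
For an integer $m\ge1$ and a real $k\ge0$, let $B(m,k)$ be the vector space of holomorphic sections $\sigma$ of $K^m$ with
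$$\int_X|\sigma|^{2/m}e^{-ku}\,dV<\infty .$$
Put $B_m=\bigcup_kB(m,k)$ and $B=\bigoplus_{m\ge1}B_m$.
\end{definition}

By H\"older's inequality,
\begin{equation}\label{eq-holder}
B(m,k)\cdot B(m',k')\subset B\Big(m+m',\frac{mk+m'k'}{m+m'}\Big).
\end{equation}

\begin{lemma}\label{lem-jets}
For each $x\in X$ there is $c>0$ such that, for large $k$, the space $B(1,k)$ realizes all jets of order at most $ck$ at $x$. Elements of $B_1$ take arbitrary prescribed values at any two distinct points.
\end{lemma}

\begin{proof}
Let $\gamma\le0$ have compact support, be smooth away from $x$, and equal $\log|z|^2$ in coordinates near $x$. For small $c$, the function $\rho+2c\gamma$ is psh. Cut off a local holomorphic $n$-form with the given jet. Correct it using the H\"ormander--Demailly estimate for $(n,1)$-forms on a Stein manifold \cite{D1}, with weight $\rho+(k-1)(\rho+2c\gamma)$. The correction is square integrable against $e^{-ku}$, and it vanishes at $x$ to order greater than $2c(k-1)-n$. For two points, use two poles.
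\end{proof}

The next statement results from applying the extension theorem of \cite{OT} successively to the hypersurfaces $z_j=z_j(y)$.

\begin{theorem}\cite{OT}\label{thm-OT}
Let $U$ be a Stein manifold, $z:U\to\CC^n$ a local biholomorphism, and $\rho$ a smooth psh function on $U$. For each $y\in U$ there is a holomorphic function $g$ on $U$ with $g(y)=1$ and
$$\int_U\frac{|g|^2e^{-\rho}}{(1+|z|^2)^{2n}}\,d\lambda(z)\le C_n(1+|z(y)|^2)^{2n}e^{-\rho(y)} .$$
Here $d\lambda(z)$ is the pull-back of Lebesgue measure.
\end{theorem}

We also recall the leading term of the Bergman kernel. Let $\shE$ be a space of holomorphic functions, or of holomorphic $n$-forms, with a finite basis $e_i$ that is orthonormal for the measure $e^{-2k\rho}dV$. The measure $b_\shE=\sum|e_i|^2e^{-2k\rho}dV$ has mass $\dim\shE$. As $k\to\infty$,
\begin{equation}\label{eq-berg}
b_\shE\le(1+o(1))\Big(\frac k{2\pi}\Big)^n\frac{(dd^c\rho)^n}{n!}
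\end{equation}
uniformly on compact sets. This follows from the mean value inequality \cite{Be}. For $\shE=B(1,2k)$ the reverse inequality also holds, by the construction of peak sections \cite{Ti}, which needs only the estimate used in Lemma \ref{lem-jets}.

\subsection{Two results from algebraic geometry}
Let $D$ be a divisor on a smooth projective variety. Its augmented base locus $\mathbf B_+(D)$ is the stable base locus of $D-\epsilon A$, for any ample $A$ and any sufficiently small rational $\epsilon>0$.

\begin{theorem}\cite[Section 6]{ELMNP}\label{thm-ELMNP}
Let $x$ be a point of a smooth projective variety. The moving Seshadri constant $D\mapsto\epsilon(\|D\|;x)$ is a continuous function on the real N\'eron--Severi space, homogeneous of degree one. It is positive exactly when $x\notin\mathbf B_+(D)$. If $D$ is a big integral divisor whose sections realize all jets of order $l$ at $x$, then $\epsilon(\|D\|;x)\ge l$.
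\end{theorem}

\begin{theorem}\cite[Theorem 9.1]{D2}\label{thm-Dem}
Let $X$ be a connected complex manifold of dimension $n$ whose even Betti numbers are finite. Suppose $X$ has a smooth strictly psh exhaustion $\rho$ such that:
\begin{enumerate}
\item $\int_X(dd^c\rho)^n<\infty$;
\item $\Ric(dd^ce^\rho)\ge-dd^c\psi$ for a continuous function $\psi\le C\rho+C'$.
\end{enumerate}
Then $X$ is biholomorphic to an affine variety $X_{\rm alg}$. Every holomorphic function $f$ with $\log|f|\le C\rho+C'$ for some constants $C,C'$ is regular on $X_{\rm alg}$.
\end{theorem}

The last sentence is a special case of the description of the coordinate ring given there.

\section{Main results}
We assume $(*)$ throughout this section.

\subsection{The field of functions}

\begin{proposition}\label{prop-dim}
There is a constant $C_0$ such that $\dim B(m,k)\le C_0\,(m(k+1))^n$ for all $m$ and $k$.
\end{proposition}

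\begin{proof}
Let $0\ne\sigma\in B(m,k)$ and $w=\log|\sigma|^2$, so that $dd^cw=4\pi[\Div\sigma]-m\Theta$. For $t>0$ put
$$I(t)=\int_Sw(x\cdot t)\,d\mu(x),\qquad n(t)=\int_{\Div\sigma\cap\{u<t\}}(dd^cu)^{n-1}.$$
The function $n(t)$ is nondecreasing. Since $d^cw(R)=Nw$, Stokes's theorem and Lemma \ref{lem-curv}(1) give, in the sense of distributions in $t$,
$$I'(t)=\int_{\{u<t\}}dd^cw\wedge(dd^cu)^{n-1}\ge4\pi n(t)-Cm .$$
On the other hand, $\int_S|\sigma|^{2/m}(x\cdot T)\,d\mu\le e^{kT}$ for a set of $T$ of infinite measure. For such $T$, Jensen's inequality gives $I(T)\le m\mu(S)(kT+C)$. Hence
$$4\pi\,n(\infty)\le m(k\mu(S)+C).$$
The form $dd^cu$ is K\"ahler near $o$. By Lelong's inequality, the order of vanishing of $\sigma$ at $o$ is at most $Cn(\infty)\le C'm(k+1)$. So $B(m,k)$ injects into the space of jets of that order at $o$.
\end{proof}

Let $\shF$ be the field of meromorphic functions $\sigma/\sigma'$ with $\sigma,\sigma'\in B_m$ for some $m$. By Lemma \ref{lem-jets}, for each $x\in X$ we can choose
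\begin{equation}\label{eq-z}
s_0,\dots,s_n\in B_1,\quad s_0(x)\ne0,\quad\text{such that the }z_j=s_j/s_0\text{ are coordinates at }x .
\end{equation}

\begin{lemma}\label{lem-field}
$\shF$ is a finite extension of $\CC(z_1,\dots,z_n)$.
\end{lemma}

\begin{proof}
Say $s_j\in B(1,k_0)$. Let $g=\sigma/\sigma'$ with $\sigma,\sigma'\in B(m,k)$, and suppose that $1,g,\dots,g^d$ are linearly independent over $\CC(z)$. Multiply the monomials of degree $l$ in $s_0,\dots,s_n$ by the sections $\sigma^i\sigma'^{\,d-i}$, $0\le i\le d$. These products are linearly independent over $\CC$. By \eqref{eq-holder} and Proposition \ref{prop-dim},
$$(d+1)\binom{l+n}n\le C_0\big(l(k_0+1)+dm(k+1)\big)^n .$$
Letting $l\to\infty$ gives $d+1\le n!\,C_0(k_0+1)^n$. This bound does not depend on $g$, so the primitive element theorem completes the proof.
\end{proof}

\subsection{The algebraic structure}
By an \emph{algebraic chart} we mean the complement $U$ of a proper analytic subset of $X$, together with a biholomorphism onto a smooth affine variety which identifies the function field of that variety with $\shF$.

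\begin{proposition}\label{prop-chart}
Every $x\in X$ lies in an algebraic chart $U$ with the following properties.
\begin{enumerate}
\item The elements of $B_m$ are regular sections of $K^m$ on $U$.
\item $e^\rho\le\sum_i|h_i|^2$ on $U$, for finitely many regular functions $h_i$ on $U$.
\item Every element of $\shF$ that is holomorphic at $x$ has the form $P/Q$, with $P,Q\in B_m$ for some $m$ and $Q(x)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an open embedding.} Choose $s_j$ and $z_j$ as in \eqref{eq-z}, and put $X_0=\{s_0\ne0\}$. By Lemma \ref{lem-field}, $\shF$ is generated by finitely many functions $\sigma_i/s_0^m$ with $\sigma_i\in B_m$. We include the $z_j$ among them. Let $Y$ be the normal affine variety whose coordinate ring is the integral closure of $\CC[\sigma_i/s_0^m]$ in $\shF$.

Each $h\in\CC[Y]$ satisfies $|h|\le C(1+\sum|\sigma_i/s_0^m|)^l$ for some $l$. Therefore $s_0^{ml}h$ is bounded by $C(|s_0|^m+\sum|\sigma_i|)^l$. So it is holomorphic on $X$, and
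\begin{equation}\label{eq-int}
s_0^{ml}h\in B_{ml}.
\end{equation}
In particular we obtain a holomorphic map $\Phi:X_0\to Y$.

Since the $z_j$ are coordinates at $x$, the map $\Phi$ sends a neighbourhood of $x$ onto a smooth branch of $Y$. A normal variety is analytically irreducible, so $Y$ is smooth at $\Phi(x)$ and $z:Y\to\CC^n$ is \'etale there. Choose a principal open set $Y'\ni\Phi(x)$ on which both properties hold. Write $dz=dz_1\wedge\dots\wedge dz_n$, and let
$$U=\{y\in X_0:\ \Phi(y)\in Y',\ dz(y)\ne0\}.$$
This set contains $x$. It is the complement of a hypersurface in $X$, so it is Stein.

The map $\Phi$ is a local biholomorphism on $U$. Suppose $\Phi(y)=\Phi(y')$ with $y,y'\in U$. An element of $\shF=\CC(Y)$ that is holomorphic at $y$ is then regular at $\Phi(y)$, so it takes the same value at $y$ and $y'$. By Lemma \ref{lem-jets}, $y=y'$. From now on we regard $U$ as an open subset of $Y'$.

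\emph{Step 2: an upper bound for $\rho$.} Let $\shE$ be the Hilbert space of holomorphic functions on $U$ for which the integral in Theorem \ref{thm-OT} is finite. It contains $1$, because $z$ has finite degree and $\rho$ is bounded below. For $g\in\shE$ put $\sigma_g=s_0^{2n}g\,dz$, a section of $K^{2n+1}$ on $U$. With $G=\sum_{j=0}^n|s_j|^2$, we have
$$\int_U|\sigma_g|^2G^{-2n}e^{-\rho}\,dV<\infty .$$
Thus $\sigma_g$ is locally square integrable on $X$, and it extends holomorphically to $X$. If $s_j\in B(1,k_0)$, H\"older's inequality bounds $\int|\sigma_g|^{2/(2n+1)}e^{-ku}dV$, for a $k$ independent of $g$, by a constant times
$$\Big(\int|\sigma_g|^2G^{-2n}e^{-\rho}dV\Big)^{\frac1{2n+1}}\Big(\int Ge^{-k_0u}dV\Big)^{\frac{2n}{2n+1}}.$$
So $\sigma_g\in B(2n+1,k)$. By Proposition \ref{prop-dim}, $\shE$ has finite dimension. Moreover $g=\sigma_g/\sigma_1$ lies in $\shF$, and so does $\kappa=dz/s_0=\sigma_1/s_0^{2n+1}$. If $g_1,\dots,g_r$ is an orthonormal basis of $\shE$, Theorem \ref{thm-OT} gives
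\begin{equation}\label{eq-rho}
e^\rho\le C_n(1+|z|^2)^{2n}\sum_i|g_i|^2\qquad\text{on }U .
\end{equation}

\emph{Step 3: the image is algebraic.} Let $Y''\subset Y'$ be the set where $g_1,\dots,g_r,\kappa$ and $1/\kappa$ are regular. It contains $U$. It is affine, being the complement of a divisor in a smooth affine variety. We show that $U=Y''$. Let $\partial U$ be the boundary of $U$ in $Y''$.

We claim that at each $b\in\partial U$, some function $s/s_0$ with $s\in B_1$ is not regular. Take $y_j\in U$ converging to $b$ in $Y''$. By \eqref{eq-rho}, $\rho(y_j)$ is bounded, so we may assume that $y_j$ converges in $X$ to a point $y$. Choose $s\in B_1$ with $s(y)\neq0$. If $s/s_0$ were regular at $b$, it would be bounded along $y_j$, and so $s_0(y)\ne0$. Then $\Phi(y)=b$ and $dz(y)=\kappa(b)s_0(y)\ne0$. This gives $b\in U$, a contradiction.

The space $B_1$ has countable dimension. So $\partial U$ lies in a countable union of hypersurfaces. Such a closed set has measure zero and does not disconnect $Y''$. Hence $U=Y''\setminus\partial U$.

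Now let $s\in B_1$. It is a rational form on $Y''$, because $s=(s/s_0)\kappa^{-1}dz$. By \eqref{eq-rho} it is locally square integrable on $Y''$, so it has no poles. Thus every $s/s_0$ is regular on $Y''$, and the claim shows that $\partial U$ is empty.

So $U$ is an algebraic chart. Property (1) holds because $s_0=\kappa^{-1}dz$ is a regular frame of $K$ on $U$. Property (2) is \eqref{eq-rho}. The local ring of $U$ at $x$ is a localization of $\CC[Y]$, so (3) follows from \eqref{eq-int}.
\end{proof}

\begin{proposition}\label{prop-qp}
Finitely many of these charts cover $X$. They make $X$ a smooth quasi-projective variety with function field $\shF$.
\end{proposition}

\begin{proof}
Two charts $U,U'$ are related by a birational map. Since $X$ is Hausdorff, $U\cap U'$ is exactly the set on which this map is a morphism from $U$ to $U'$. So it is Zariski open in $U$. A finite union $W$ of charts is therefore an algebraic variety, and has finite Betti numbers.

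Suppose the analytic set $X\setminus W$ is nonempty, of dimension $d$. The space $H^{2n-2d}(X,W;\RR)$ is the top Borel--Moore homology of $X\setminus W$. It is a product of copies of $\RR$, one for each $d$-dimensional irreducible component. It has finite dimension because $X$ and $W$ have finite Betti numbers. So there are finitely many such components. Adding a chart through one point of each lowers the dimension of $X\setminus W$. After finitely many steps we have $W=X$.

By Lemma \ref{lem-jets} and noetherianity, finitely many elements of $B_1$ define an injective morphism from $X$ to a projective space. By Zariski's main theorem, $X$ is quasi-projective.
\end{proof}

From now on, the word regular refers to this algebraic structure.

\subsection{Sections of the anticanonical bundle}
Choose a smooth projective compactification $\bar X$ such that $D=\bar X\setminus X$ is a divisor. Let $|s_D|$ be the norm of its canonical section for a semialgebraic continuous metric.

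\begin{proposition}\label{prop-eta}
The variety $X$ is quasi-affine, and $K^{-1}$ has finitely many regular sections $\eta_1,\dots,\eta_r$ without common zeros on $X$. Moreover, for some integer $l\ge1$,
\begin{equation}\label{eq-loj}
e^\rho\le C|s_D|^{-2l}.
\end{equation}
\end{proposition}

\begin{proof}
Take the minimum, over a finite cover by charts, of the bounds in Proposition \ref{prop-chart}(2). This is a semialgebraic function on $X$ that dominates $e^\rho$ and is bounded on compact sets. Its supremum over $\{|s_D|\ge\epsilon\}$ is a finite semialgebraic function of $\epsilon$, so it grows at most polynomially in $1/\epsilon$. This proves \eqref{eq-loj}.

Let $k$ be an integer. Each $s\in B(1,k)$ is a regular $n$-form on $X$ with $\int|s|^2|s_D|^{2lk}dV<\infty$. Hence
$$B(1,k)\subset H^0(\bar X,K_{\bar X}+lkD).$$
Fix $x\in X$. By Lemma \ref{lem-jets}, for large $k$ the divisor $K_{\bar X}+lkD$ is big and its sections realize all jets of order at most $ck$ at $x$. By Theorem \ref{thm-ELMNP},
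$$\epsilon(\|D\|;x)=\lim_{k\to\infty}\frac1{lk}\,\epsilon(\|K_{\bar X}+lkD\|;x)\ge\frac cl>0 .$$
Therefore $\mathbf B_+(D)\subset D$.

It follows that there are an integer $m$ and a very ample divisor $A$ such that $mD-A$ has no base points on $X$. After taking multiples, we may assume that $A-K_{\bar X}$ is globally generated. Then $mD-K_{\bar X}$ has no base points on $X$, which gives the $\eta_i$. Also, the sections of $mD$ give a locally closed embedding of $X$, and one of them has no zeros on $X$. So $X$ is quasi-affine.
\end{proof}

\subsection{Growth along the leaves}
The estimate \eqref{eq-loj} says that $u$ grows no faster than the algebraic structure allows. We now need an estimate in the opposite direction. A subset of $S$ is called \emph{invariant} if it is Borel and preserved by the flow of $R$.

\begin{lemma}\label{lem-PL}
Let $w\ge0$ be continuous on $\{u\ge0\}$ and subharmonic on the leaves. Let $a\ge0$. Suppose that, for every invariant set $E$,
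\begin{equation}\label{eq-PL}
\liminf_{T\to\infty}\frac1T\int_Ew(x\cdot T)\,d\mu(x)\le a\,\mu(E).
\end{equation}
Then $w\le\max_Sw+au$ on $\{u\ge0\}$. The hypothesis holds in particular if
$$\liminf_{T\to\infty}\frac1T\log\int_Se^{w(x\cdot T)}d\mu(x)\le a .$$
\end{lemma}

\begin{proof}
Put $w_0=\max_Sw$. For $x\in S$ define
$$a(x)=\sup_{\Re\tau>0}\frac{w(x\cdot\tau)-w_0}{\Re\tau}.$$
This is a Borel function, constant on the orbits of $R$.

The function $\tau\mapsto w(x\cdot\tau)$ is bounded on the strip $0\le\Re\tau\le T$, because $\{0\le u\le T\}$ is compact. Seen from $\tau=t+is_0$, the harmonic measure of the right edge of this strip has density
$$P_T(\tau,s)=\frac1{2T}\,\frac{\sin(\pi t/T)}{\cosh(\pi(s-s_0)/T)+\cos(\pi t/T)}$$
and mass $t/T$. Hence
$$w(x\cdot\tau)\le w_0+\int_\RR w(x\cdot(T+is))\,P_T(\tau,s)\,ds .$$
For fixed $\tau$, the ratio $P_T(\tau,s)/P_T(1,s)$ tends to $\Re\tau$ as $T\to\infty$, uniformly in $s$. Since $w\geq0$, we obtain
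$$a(x)\le\liminf_{T\to\infty}\int_\RR w(x\cdot(T+is))\,P_T(1,s)\,ds .$$

Integrate this over an invariant set $E$. By Fatou's lemma, the invariance of $\mu$, and \eqref{eq-PL},
$$\int_Ea(x)\,d\mu\le\liminf_{T\to\infty}\frac1T\int_Ew(x\cdot T)\,d\mu\le a\,\mu(E).$$
Taking $E=\{x:a(x)>a\}$ shows that this set has measure zero. So $w\le w_0+au$ almost everywhere, and then everywhere by continuity.

The last statement follows from Jensen's inequality, applied to the probability measure $\mu|_E/\mu(E)$.
\end{proof}

\begin{proposition}\label{prop-growth}
For every $j\in\ZZ$, each regular section $\sigma$ of $K^j$ on $X$ satisfies $|\sigma|\le C_1e^{C_2u}$ for some constants $C_1,C_2$. The ring of regular functions on $X$ is $\shA$.
\end{proposition}

\begin{proof}
Let $x\in S$, and take $s_0$ as in \eqref{eq-z}. Proposition \ref{prop-chart}(3), applied to $\sigma/s_0^j$, gives a homogeneous $Q\in B$ with $Q(x)\ne0$ and $Q\sigma\in B$. Since $S$ is compact, after taking powers we find $Q_1,\dots,Q_p\in B(m,k)$ without common zeros on $S$, such that $Q_i\sigma\in B(m+j,k)$. Write $|Q|^2=\sum|Q_i|^2$. The function
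$$w=\max\big(0,\ \log|\sigma|^2-|j|(n-1)\log(1+u)\big)$$
is subharmonic on the leaves by Lemma \ref{lem-curv}(2). On $\{u\ge0\}$, wherever $|Q|\neq0$, it satisfies
\begin{equation}\label{eq-split}
w\le\log\big(|Q|^2+|Q|^2|\sigma|^2\big)-\log|Q|^2 .
\end{equation}
Let $E$ be an invariant set with $\mu(E)>0$. We estimate the two terms on the right.

\emph{The first term.} There is a sequence $T\to\infty$ along which
$$\int_S\sum_i\big(|Q_i|^{2/m}+|Q_i\sigma|^{2/(m+j)}\big)(x\cdot T)\,d\mu\le e^{kT}.$$
Put $m'=\max(m,m+j)$. Along this sequence, Jensen's inequality gives
$$\int_E\log\big(|Q|^2+|Q|^2|\sigma|^2\big)(x\cdot T)\,d\mu\le\mu(E)\,(m'kT+C_E),$$
where $C_E$ does not depend on $T$.

\emph{The second term.} Let $v=\log|Q|^2-m(n-1)\log(1+u)$. The function $\tau\mapsto\int_Ev(x\cdot\tau)\,d\mu$ is subharmonic by Lemma \ref{lem-curv}(2). It depends only on $\Re\tau$, because $E$ is invariant. So it is a convex function of $\Re\tau$.

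The function $v$ is smooth near $S$, since the $Q_i$ have no common zeros there. So the value and the derivative of this convex function at $0$ are bounded by $C\mu(E)$, where $C=\max_S(|v|+|Nv|)$ does not depend on $E$. A convex function lies above its tangent line. Therefore
$$\int_E\log|Q|^2(x\cdot T)\,d\mu\ge-C\mu(E)(1+T)\qquad(T\ge0).$$

By \eqref{eq-split}, the hypothesis of Lemma \ref{lem-PL} holds with $a=m'k+C$. This proves the bound on $|\sigma|$.

The case $j=0$ shows that regular functions lie in $\shA$. Conversely, let $f\in\shA$ and $0\ne s\in B_1$. Then $fs\in B_1$, so $f\in\shF$. A holomorphic element of $\shF$ is regular.
\end{proof}

\subsection{Burns's conjecture}

\begin{theorem}\label{thm-affine}
The variety $X$ is affine, with coordinate ring $\shA$. For any finite set of generators $F$ of $\shA$ there is $C>0$ such that, outside a compact set,
$$C^{-1}u-C\le\log(1+|F|)\le Cu+C.$$
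\end{theorem}

\begin{proof}
We check the hypotheses of Theorem \ref{thm-Dem}. The Betti numbers of $X$ are finite, and the volume is finite by \eqref{eq-vol}. Let $\Omega=dd^ce^\rho$. Outside a compact set $e^\rho=\chi(u)$, where $\chi(t)=\exp(t+e^{-t})$. There
$$\Omega^n=n\,\chi'(u)^{n-1}\chi''(u)\,dV\le Ce^{nu}dV .$$
Take $\eta_1,\dots,\eta_r$ from Proposition \ref{prop-eta}, and put
$$\psi=\frac12\log\sum_i|\eta_i|_\Omega^2 ,$$
where the norm is the one induced by $\Omega$. This function is smooth, because the $\eta_i$ have no common zeros. In local coordinates $2\psi$ is the sum of $\log\det\Omega$ and a psh function. So $\Ric(\Omega)\ge-dd^c\psi$. Finally, $|\eta_i|_\Omega^2$ is a constant multiple of $|\eta_i|^2\,\Omega^n/dV$. By Proposition \ref{prop-growth}, $\psi\le C\rho+C'$.

Thus $X$ is biholomorphic to an affine variety $X_{\rm alg}$ with $\shA\subset\CC[X_{\rm alg}]$. Since $X$ is quasi-affine, the fraction field of $\shA$ is $\shF$, of transcendence degree $n$. So each $f\in\CC[X_{\rm alg}]$ is algebraic over $\shF$. A holomorphic function on a smooth variety that is algebraic over the function field is regular. Hence $\CC[X_{\rm alg}]=\shA$. The open immersion $X\to\operatorname{Spec}\shA=X_{\rm alg}$ is then bijective, so it is an isomorphism.

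The upper bound for $|F|$ holds by the definition of $\shA$. The map $F$ is proper and semialgebraic, so $|s_D|^{-1}\le C(1+|F|)^{l'}$ for some $l'$. The lower bound now follows from \eqref{eq-loj}.
\end{proof}

\begin{remark}
A quasi-affine Stein variety need not be affine \cite{Ne}, and Theorem \ref{thm-Dem} is what closes this gap. It is used only in Theorem \ref{thm-affine} and Corollary \ref{cor-good}.
\end{remark}

\begin{corollary}\label{cor-good}
An entire tube $T^*M$ is the complex locus of a smooth affine variety over $\RR$ whose real locus is $M$.
\end{corollary}

\begin{proof}
The antiholomorphic involution $\iota(p)=-p$ preserves $u$. So $f\mapsto\overline{f\circ\iota}$ is a conjugation of $\shA$. It defines a real form of $X$, whose real points are the fixed points of $\iota$.
\end{proof}

The inclusion $M\subset T^*M$ is a homotopy equivalence, so this variety is a good complexification.

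\subsection{Dimension of the quantum spaces}
Apply Lemma \ref{lem-PL} to $w=\log^+(|f|/\max_S|f|)$. For $f\in\shA_\lambda$ and $\lambda\ge0$, it gives
\begin{equation}\label{eq-BW}
|f|\le e^{\lambda u}\max_S|f|\qquad\text{on }\{u\ge0\}.
\end{equation}
By the maximum principle, $\shA_0$ consists of the constants.

\begin{theorem}\label{thm-weyl}
Each $\shA_\lambda$ is finite-dimensional, and $\dim\shA_\lambda\sim\frac{\mu(S)}{n!}\big(\frac\lambda{2\pi}\big)^n$ as $\lambda\to\infty$.
\end{theorem}

\begin{proof}
Multiplication by a nonzero element of $B_1$ embeds $\shA_\lambda$ in some $B(1,k)$. So its dimension is finite.

For the upper bound, fix $\epsilon>0$ and give $\shE=\shA_\lambda$ the $L^2$ norm for the measure $e^{-2(1+\epsilon)\lambda\rho}dV$. For $\lambda\ge1$, the mean value inequality gives $\max_S|f|^2\le e^{C\lambda}\|f\|^2$. By \eqref{eq-BW},
$$b_\shE\le e^{C'\lambda-2\epsilon\lambda u}\,dV\qquad\text{on }\{u\ge0\}.$$
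For $T$ large and fixed, the mass of $b_\shE$ on $\{u\ge T\}$ therefore tends to zero as $\lambda\to\infty$. On $\{u\le T\}$ we use \eqref{eq-berg} and \eqref{eq-vol}. This gives
$$\limsup_{\lambda\to\infty}\lambda^{-n}\dim\shA_\lambda\le\frac{(1+\epsilon)^n\mu(S)}{(2\pi)^n\,n!}.$$
Now let $\epsilon\to0$.

For the lower bound, the reverse of \eqref{eq-berg} gives
$$\dim B(1,2k)\ge(1-o(1))\frac{\mu(S)}{n!}\Big(\frac k{2\pi}\Big)^n .$$
Fix a nonzero regular section $\eta$ of $K^{-1}$, with $|\eta|\le C_1e^{C_2u}$ and $C_2\geq0$. If $s\in B(1,2k)$, the function $f=\eta s$ satisfies $\int|f|^2e^{-2(k+C_2)u}dV<\infty$. Lemma \ref{lem-PL}, applied to $w=\log^+|f|^2$, gives $\deg f\le k+C_2$. So $B(1,2k)$ injects into $\shA_{k+C_2}$.
\end{proof}

\subsection{Convergence of quantum spaces}
Let $X=T^*M$ be an entire tube. We now use the notation of Subsection \ref{sec-tube}, so that $u=|p|$ and $S$ is the unit cosphere bundle. The results above apply after modifying $u$ near $M$ and subtracting a constant. Restriction to $M$ is injective on holomorphic functions, and we identify $\shA$ with its image in $L^2(M)$.

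\begin{definition}
For $\lambda\ge0$, let $\shH_{0,\lambda}$ be the orthogonal complement of $\bigcup_{\lambda'<\lambda}\shA_{\lambda'}$ in $\shA_\lambda$, for the inner product of $L^2(M)$.
\end{definition}

\begin{theorem}\label{thm-limit}
The set of $\lambda$ with $\shH_{0,\lambda}\ne0$ is discrete, and $L^2(M)=\widehat\bigoplus_\lambda\shH_{0,\lambda}$. Let $\lambda>0$ and $0\neq s_0\in\shH_{0,\lambda}$. Then $s_t=e^{t\hat H}s_0$ lies in $\shH_t$ for all $t>0$, and
$$\lim_{t\to\infty}\frac{\|(u-\lambda)s_t\|+\|\nabla_Rs_t\|}{\|s_t\|}=0 .$$
Every weak limit of the probability measures $|s_t|^2\omega^n/(n!\,\|s_t\|^2)$ is a probability measure on $\{u=\lambda\}$ invariant under the geodesic flow.
\end{theorem}

\begin{proof}
Discreteness follows from Theorem \ref{thm-weyl}. The algebra $\shA$ separates points by Propositions \ref{prop-eta} and \ref{prop-growth}. On $M$ it is closed under complex conjugation, since $f\mapsto\overline{f\circ\iota}$ preserves degrees. By the Stone--Weierstrass theorem it is dense in $L^2(M)$. This proves the decomposition.

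Let $f\in\shA$ restrict to $s_0$, so that $\deg f=\lambda$. By \eqref{eq-st} and \eqref{eq-BW}, $s_t\in\shH_t$. For $T\ge0$ define $f_T\in C^\infty(S)$ by $f_T(x)=f(Tx)$.

The operator $\hat u=-iR$ is the self-adjoint generator of the geodesic flow on $L^2(S,\mu)$. The $L^2(S)$-valued map $T+is\mapsto e^{is\hat u}f_T$ is holomorphic for $T>0$ and continuous up to $T=0$. Apply the spectral projector of any bounded interval and compare boundary values. This shows that $f_T=e^{T\hat u}f_0$. Thus
$$\|f_T\|^2=\int_\RR e^{2Ty}\,d\nu(y),$$
where $\nu$ is the spectral measure of $f_0$. It has finite second moment, because $f_0$ is smooth.

Let $\lambda'=\sup\supp\nu$. Then $\frac1{2T}\log\|f_T\|^2$ tends to $\lambda'$, so $\lambda'\le\lambda$. Lemma \ref{lem-PL}, applied to $w=\log^+|f|^2$, gives $\lambda\le\max(\lambda',0)$. Hence $\lambda'=\lambda$.

The operators $u$ and $\hat u$ commute on $L^2(X)$. By \eqref{eq-st}, their joint distribution in the state $s_t$ is proportional to
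$$e^{t(2uy-u^2)}\,u^{n-1}\,du\,d\nu(y)\qquad\text{on }[0,\infty)\times(-\infty,\lambda].$$
On this set, $2uy-u^2$ attains its maximum $\lambda^2$ only at $(\lambda,\lambda)$, and this point lies in the support of the measure. Outside any neighbourhood of it, $2uy-u^2\le\lambda^2-\epsilon$ for some $\epsilon>0$. For $t\ge1$, the integral of $(u-\lambda)^2+(y-\lambda)^2$ over that outer region is $O(e^{t(\lambda^2-\epsilon)})$. The total mass is at least $c\,e^{t(\lambda^2-\epsilon/2)}$ for some $c>0$. It follows that
$$\|(u-\lambda)s_t\|+\|(\hat u-\lambda)s_t\|=o(\|s_t\|).$$
By \eqref{eq-ops}, $\nabla_R=i(\hat u-u)$, which gives the stated limit.

In particular the probability measures are tight, and their limits are carried by $\{u=\lambda\}$. For $g\in C^\infty_c(X\setminus M)$,
$$\int_X(Rg)\,|s_t|^2\,\omega^n=-2\Re\int_Xg\,\langle\nabla_Rs_t,s_t\rangle\,\omega^n=o(\|s_t\|^2).$$
So the limits are invariant under the flow of $R$.
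\end{proof}

\section{Appendix}

\subsection{List of notations}
\begin{center}
\begin{tabular}{lll}
$u$ && Monge--Amp\`ere exhaustion; $u=|p|$ on a tube\\
$\rho$ && strictly psh function with $\rho-u$ bounded\\
$N,\ R$ && vector fields spanning the leaves, $R=JN$\\
$x\cdot\tau$ && holomorphic parametrization of the leaf through $x$\\
$S,\ \mu$ && a level set of $u$ and its contact volume\\
$dV$ && volume form equal to $du\wedge\mu$ at infinity\\
$\Theta$ && curvature of $K$ for the metric given by $dV$\\
$B(m,k)$ && sections of $K^m$ with $|\sigma|^{2/m}e^{-ku}$ integrable\\
$\shF$ && field of quotients of elements of $B$ of equal degree\\
$\shA_\lambda,\ \shA$ && holomorphic functions of degree $\le\lambda$, of finite degree\\
$\bar X,\ D$ && smooth compactification and its boundary divisor\\
$\hat u,\ \hat H$ && pre-quantum operators of $u$ and $H=u^2/2$\\
$\shH_t$ && quantum space at imaginary time $t$\\
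$\shH_{0,\lambda}$ && degree $\lambda$ part of $\shH_0=L^2(M)$
\end{tabular}
\end{center}

\end{document}
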